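\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\title{\large\bf The Exact Arithmetic Condition for the Convergence\\ of Lindstedt Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine, in every dimension $d\ge2$, the frequency vectors for which the Lindstedt series of all nondegenerate analytic nearly integrable Hamiltonians converge. The condition asks for a decreasing sequence of seminorms whose decrements pay for the small divisors. We then compare it with Brjuno's condition. The two agree for $d=2$, and ours is strictly weaker for every $d\ge3$. Finally we apply it to holomorphic vector fields. It follows that for $d\ge3$ Brjuno's condition is necessary neither in Kolmogorov's theorem nor in Siegel's linearization theorem.
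\end{abstract}

\section{Introduction and statement of the main results}

The convergence of the Lindstedt series for quasi-periodic motions with fixed frequencies is a question that goes back to Poincar\'e \cite{Po}. For Diophantine frequencies it was settled by Kolmogorov \cite{Ko} and Moser \cite{Mo}; see also Eliasson \cite{El}. In the related linearization theorem of Siegel \cite{Si}, Brjuno \cite{Br} replaced the Diophantine condition by a much weaker one, and R\"ussmann \cite{Ru} obtained invariant tori under that condition.

For two frequencies Brjuno's condition is optimal. This was shown by Yoccoz \cite{Yo} for holomorphic germs of one variable, by Davie \cite{Da} and Berretti and Gentile \cite{BG} for the Lindstedt series of the semistandard and standard maps, and by Bounemoura \cite{Bo} for twist maps and Hamiltonians with two degrees of freedom. For three or more frequencies the optimal condition is a long-standing problem; see \cite{MY,Bo}. The counterexamples of Bessi \cite{Be} and Bounemoura \cite{Bo} require exponentially small divisors, which leaves a wide gap. In this paper we find a necessary and sufficient condition for convergence in all dimensions.

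Let $d\ge2$, and let $\omega\in\R^d$ be {\it nonresonant}, that is, $\omega\cdot\nu\ne0$ for $\nu\in\Z^d\setminus\{0\}$. Consider a Hamiltonian
\begin{equation}\label{H}
H=H_0(p)+\e P(q,p,\e),\qquad \nabla H_0(0)=\omega,\quad \det H_0''(0)\ne0,
\end{equation}
which is real analytic for $q\in\T^d=\R^d/2\pi\Z^d$ and small $(p,\e)$. Put $\p=\omega\cdot\nabla_\theta$ and $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. An invariant torus with frequency $\omega$ is a solution of
\begin{equation}\label{inv}
\p K=J\nabla H(K),\qquad K(\theta)=(\theta+u(\theta),v(\theta)),\quad\theta\in\T^d.
\end{equation}
We say that {\it the Lindstedt series of $H$ converges} if \eqref{inv} has a solution $(u,v)$ which is real analytic in $(\theta,\e)$ near $\T^d\times\{0\}$ and vanishes at $\e=0$. After a translation of $\theta$ the mean $\langle u\rangle$ is zero, and the expansion in $\e$ is then the classical Lindstedt series.

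We sort the divisors by size. Set
\[
b(\nu)=\log\frac1{|\omega\cdot\nu|},\qquad
R_j=\{\nu\in\Z^d\setminus\{0\};\ 2^j\le b(\nu)<2^{j+1}\},\quad j\ge0,
\]
and let $|\cdot|$ be the Euclidean norm. We say that $\omega$ satisfies the {\it seminorm condition} if for every $\delta>0$ there are an integer $j_0$ and seminorms $h_j$ on $\R^d$, $j\ge j_0$, such that
\begin{equation}\label{S}
\delta|\cdot|\ge h_{j_0}\ge h_{j_0+1}\ge\cdots,\qquad
h_j(\nu)-h_{j+1}(\nu)\ge b(\nu)\quad\mbox{for all }\nu\in R_j .
\end{equation}
Seminorms are the support functions of symmetric compact convex sets. So \eqref{S} describes nested convex sets, from which each small divisor cuts a cap of depth $b(\nu)/|\nu|$ in the direction of $\nu$.

Our main result is the following.

\begin{theorem}\label{t1}
For a nonresonant $\omega\in\R^d$ the following statements are equivalent.
\begin{itemize}
\item[$(a)$] The Lindstedt series of every Hamiltonian \eqref{H} converges.
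\item[$(b)$] The Lindstedt series of $\omega\cdot p+\frac12|p|^2+\e V(q)$ converges for every real analytic function $V$ on $\T^d$.
\item[$(c)$] $\omega$ satisfies the seminorm condition.
\end{itemize}
\end{theorem}

To compare $(c)$ with the classical condition, put
\[
\beta_k=2^{-k}\max_{0<|\nu|\le2^k}\max\{b(\nu),0\},\qquad k\ge0.
\]
{\it Brjuno's condition} is $\sum\beta_k<\infty$. It is what \eqref{S} becomes when only multiples of the Euclidean norm are allowed.

\begin{theorem}\label{t2}
Let $\mathcal S$ be the set of nonresonant vectors in $\R^d$ that satisfy the seminorm condition.
\begin{itemize}
\item[$(a)$] If $\sum\beta_k<\infty$ then $\omega\in\mathcal S$. If $\omega\in\mathcal S$ then $\sum\beta_k^{d/2}<\infty$. In particular, for $d=2$ the seminorm condition is Brjuno's condition.
\item[$(b)$] For $d\ge3$, the vectors $\omega\in\mathcal S$ with $\sum\beta_k^\tau=\infty$ for all $1\le\tau<d/2$ are dense in $\R^d$.
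\item[$(c)$] For $d\ge3$, the nonresonant vectors $\omega\notin\mathcal S$ with $\sum\beta_k^\tau<\infty$ for all $\tau>1$ are dense in $\R^d$.
\end{itemize}
\end{theorem}

Thus both exponents in $(a)$ are sharp. For $d\ge3$, Kolmogorov's theorem holds at a dense set of frequencies that violate Brjuno's condition. The same phenomenon occurs in Siegel's problem.

\begin{theorem}\label{t3}
If $\omega\in\mathcal S$, then every holomorphic system
\begin{equation}\label{vf}
\dot z=\Lambda z+f(z),\qquad \Lambda={\rm diag}(\omega_1,\ldots,\omega_d),\quad f(z)=O(|z|^2),
\end{equation}
is holomorphically linearizable near $0\in\mathbb C^d$. For $d\ge3$ there is $\omega\in\mathcal S$ for which $\sum\beta_k$ diverges even if only vectors $\nu$ with positive entries are used to define $\beta_k$. For this $\omega$ the eigenvalues of $\Lambda$ violate the condition of \cite{Br}.
\end{theorem}

Our proof of sufficiency resembles the method of Zhang \cite{Zh} for nonautonomous normal forms. He splits the homological equation into blocks, pays for the nonuniformity of their inverses out of the exponential decay of the coefficients, and records how much decay is left after each step. In our proof the blocks are Fourier modes. The new point is that the remaining decay rate is a seminorm instead of a number, so that a block is paid for only in its own direction.

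Several ingredients are borrowed. The algebra of our Newton step is that of de la Llave, Gonz\'alez, Jorba and Villanueva \cite{LGJV}. Complex potentials with one-sided spectrum, for which no cancellations occur, come from the semistandard map \cite{GP,Da,BM}. The use of polynomial dependence on the perturbation follows Ilyashenko \cite{Il} and P\'erez-Marco \cite{PM}. None of the cited theorems is needed in the proofs.

We stress that the necessity in Theorem \ref{t1} concerns tori which depend analytically on $\e$. We do not decide whether, for $d\ge3$ and $\omega\notin\mathcal S$, tori can always persist without such dependence. Our comparison with earlier work is limited to the papers cited, and may miss very recent preprints.

Sections \ref{s2}, \ref{s3} and \ref{s4} contain the proofs of Theorems \ref{t1}, \ref{t2} and \ref{t3}, in this order.

\section{Proof of Theorem \ref{t1}}\label{s2}

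We first prove three auxiliary results. The first one is used for sufficiency, and the other two for necessity.

\subsection{Auxiliary results}

For a seminorm $w$ and $f=\sum f_\nu e^{i\nu\cdot\theta}$ put $\|f\|_w=\sum|f_\nu|e^{w(\nu)}$. The function $f$ may be vector or matrix valued. Since $w$ is subadditive, $\|fg\|_w\le\|f\|_w\|g\|_w$. Given $M>1$, define
\[
\Pi f=\sum_{0<|\omega\cdot\nu|\le1/M}f_\nu e^{i\nu\cdot\theta},\qquad
\G f=\sum_{|\omega\cdot\nu|>1/M}\frac{f_\nu}{i\omega\cdot\nu}e^{i\nu\cdot\theta}.
\]
Then
\begin{equation}\label{hom}
\p\G f=\G\p f=f-\langle f\rangle-\Pi f,\qquad \|\G f\|_w\le M\|f\|_w .
\end{equation}

\begin{lemma}\label{scale}
Let $\omega\in\mathcal S$ and $\sigma>0$. There are norms $w_t$, defined for large real $t$ and nonincreasing in $t$, with $\frac\sigma2|\cdot|\le w_t\le\sigma|\cdot|$ and the following property. Write $\|\cdot\|_t=\|\cdot\|_{w_t}$. If $t\in\frac12\Z$ is large, $M=\exp(2^t)$ and $s\in\{t,t+\frac14\}$, then
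\begin{equation}\label{loss}
\|Df\|_{s+1/4}\le M\|f\|_s,\qquad \|\Pi f\|_{s+1/4}\le M^{-12}\|f\|_s .
\end{equation}
\end{lemma}

\begin{proof}
Take seminorms $h_j$ satisfying \eqref{S} with $\delta=\sigma/768$. For large integers $n$ put
\[
w_n=96\sum_{r\ge0}2^{-r}h_{n+r}+\Big(\frac\sigma2+2^{-n}\Big)|\cdot|,
\]
and interpolate linearly in $t$ between integers. The stated bounds on $w_t$ hold.

Let $n=\lfloor t\rfloor$. Then $w_s-w_{s+1/4}=\frac14(w_n-w_{n+1})\ge2^{-n-3}|\cdot|$. So differentiation costs at most a factor $2^{n+3}\le M$.

If $0<|\omega\cdot\nu|\le1/M$, then $\nu\in R_j$ for some $j\ge n$. The term $r=j-n$ gives
\[
w_s(\nu)-w_{s+1/4}(\nu)\ge24\cdot2^{n-j}b(\nu)\ge24\cdot2^n\ge12\log M .
\]
This proves the second inequality.
\end{proof}

For a unit vector $\zeta$ let
\[
\C=\C_\zeta=\{x\in\R^d;\ x\cdot\zeta\ge\tfrac{\sqrt3}2|x|\},\qquad \C^*=(\C\cap\Z^d)\setminus\{0\}.
\]
This is a convex cone, and $x\cdot y\ge\frac12|x||y|$ for all $x,y\in\C$.

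\begin{proposition}\label{pos}
Assume statement $(b)$ of Theorem \ref{t1}. For every unit vector $\zeta$ and every $\delta>0$ there are $s>0$ and a function $g:\C^*\to\R$ with the following properties.
\begin{itemize}
\item[$(i)$] $g(\nu)\le\delta\,\nu\cdot\zeta$ for all $\nu\in\C^*$.
\item[$(ii)$] Let $\nu=\gamma+\sum_{\mu\in\C^*}n_\mu\mu$ be a finite sum, with $\gamma\in\C^*$ and integers $0\le n_\mu\le|\gamma|$. If $b(\nu)\ge s$, then
\[
g(\nu)\ge b(\nu)+\sum n_\mu g(\mu).
\]
\end{itemize}
\end{proposition}

\begin{proof}
For the Hamiltonians in $(b)$, equation \eqref{inv} reads $v=\p u$ and
\begin{equation}\label{mech}
\p^2u=-\e\nabla V(\theta+u).
\end{equation}
We normalize by $\langle u\rangle=0$ and $u|_{\e=0}=0$. Writing $u=\sum\e^nu_n=\sum\e^nu_{n,\nu}e^{i\nu\cdot\theta}$, we have $u_{n,0}=0$ and
\begin{equation}\label{rec}
(\omega\cdot\nu)^2u_{n,\nu}=\mbox{the coefficient of $\e^{n-1}e^{i\nu\cdot\theta}$ in }\nabla V(\theta+u),\qquad\nu\ne0.
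\end{equation}
These relations determine the coefficients $u_{n,\nu}(V)$ recursively.

Put $\sigma=\delta/4$. Let $X$ be the Banach space of real functions with finite norm $\|V\|=\sum|V_\nu|e^{\sigma|\nu|}$. On each finite dimensional subspace of $X$, the map $V\mapsto u_n$ is a homogeneous polynomial of degree $n$ whose coefficients are analytic functions of $\theta$. Indeed, if this holds below order $n$, then \eqref{rec} shows that every $u_{n,\nu}$ is a homogeneous polynomial of degree $n$. By interpolation, the coefficients of $u_n$ are finite linear combinations of analytic functions $u_n(V)$.

For $m>4/\sigma$ let $F_m$ be the set of $V\in X$ for which \eqref{mech} has a normalized holomorphic solution on $\{|{\rm Im}\,\theta|<1/m,\ |\e|<1/m\}$ with $|u|\le\sigma/2$. These sets are closed by Montel's theorem, and they cover $X$ by $(b)$. By Baire's theorem some $F_m$ contains a closed ball, with centre $V_0$ and radius $r>0$. On this ball $|u_{n,\nu}|\le\sigma m^n$.

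The symmetric $n$-linear form associated with $u_{n,\nu}$ is
\[
(W_1,\ldots,W_n)\longmapsto\frac1{n!}\sum_{A\subset\{1,\ldots,n\}}(-1)^{n-\#A}\,u_{n,\nu}\Big(V_0+\sum_{l\in A}W_l\Big).
\]
Taking $\|W_l\|=r/n$ shows that its norm is at most $\sigma(2em/r)^n$. We extend it complex linearly, which costs at most a factor $2^n$. Hence there is $\kappa>0$ such that
\begin{equation}\label{up}
|u_{n,\nu}(W)|\le(\kappa\|W\|)^n
\end{equation}
for all $n,\nu$ and all complex trigonometric polynomials $W$. The polynomial identities \eqref{rec} remain valid for such $W$.

Now take
\[
W=-c\sum_{\gamma\in\C^*,\ |\gamma|\le Q}e^{-2\sigma|\gamma|}e^{i\gamma\cdot\theta},
\]
where $c>0$ is so small that $\kappa\|W\|\le\frac12$ for all $Q$. By \eqref{rec}, each monomial of $u_{n,\nu}(W)$ involves $n$ frequencies $\gamma\in\C^*$ with sum $\nu$. Therefore $z_\nu=i\sum_nu_{n,\nu}(W)$ is a finite sum, vanishes for $\nu\notin\C^*$, and is independent of $Q\ge2|\nu|$. We use this value for each $\nu$. By \eqref{up} we have $|z_\nu|\le1$, and \eqref{rec} becomes
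\begin{equation}\label{z}
z_\nu=c\,e^{2b(\nu)}\sum_{\gamma+\sum n_\mu\mu=\nu}e^{-2\sigma|\gamma|}\,\gamma\prod_\mu\frac{(\gamma\cdot z_\mu)^{n_\mu}}{n_\mu!},
\end{equation}
where $\gamma,\mu\in\C^*$ and $n_\mu\ge0$.

Induction on $\nu\cdot\zeta$ shows that all terms of \eqref{z} belong to $\C$ and that $z_\nu\in\C\setminus\{0\}$. So $z_\nu\cdot\zeta$ is bounded below by the contribution of any single term. If $n_\mu\le|\gamma|$ then $|\gamma|^{n_\mu}\ge n_\mu!$, and we obtain
\[
|z_\nu|\ge\frac c2\,e^{2b(\nu)-2\sigma|\gamma|}\prod_\mu\Big(\frac{|z_\mu|}2\Big)^{n_\mu}.
\]
Put $g(\nu)=\log(|z_\nu|/2)+4\sigma\,\nu\cdot\zeta$. Then $(i)$ holds. Since $|\gamma|\le2\gamma\cdot\zeta$, the last inequality gives
\[
g(\nu)\ge2b(\nu)+\log(c/4)+\sum n_\mu g(\mu).
\]
This proves $(ii)$ with $s=\max\{1,\log(4/c)\}$.
\end{proof}

Call a vector $\nu\in R_j$ {\it strong} if $|\nu|\le b(\nu)^2$. The other vectors are harmless, because
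\begin{equation}\label{weak}
b(\nu)\le2^{-j}|\nu|\qquad\mbox{if $\nu\in R_j$ is not strong.}
\end{equation}
So they are paid for by the seminorms $2^{1-j}|\cdot|$. Let $\mathcal J$ be the set of indices $j$ for which $R_j$ contains a strong vector. This set is very sparse.

\begin{lemma}\label{sparse}
Let $A>1$. If $j_0$ is large, then $\mathcal J\cap[j_0,\infty)$ is a union of at most $2d$ sequences $j_1<j_2<\cdots$, finite or infinite, each satisfying $j_{m+1}>Aj_m$.
\end{lemma}

\begin{proof}
Suppose that $[j,Aj]$ contains $2d+1$ elements of $\mathcal J$. Taking every second one, we find vectors $\nu_0,\ldots,\nu_d$ with
\[
b(\nu_0)\ge2^j,\qquad b(\nu_{l+1})\ge2b(\nu_l),\qquad|\nu_l|\le Q=4^{Aj+1}.
\]
By Cramer's rule and Hadamard's inequality there is a nontrivial integer relation $\sum c_l\nu_l=0$ with $|c_l|\le Q^d$. Let $l$ be the first index with $c_l\ne0$. Taking the scalar product with $\omega$ gives $e^{-b(\nu_l)}\le dQ^de^{-2b(\nu_l)}$. Hence $2^j\le\log(dQ^d)$, which is false for large $j$.

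It remains to list $\mathcal J\cap[j_0,\infty)$ in increasing order and to group the elements by their position modulo $2d$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Statement $(b)$ is a special case of $(a)$.

\medskip
\noindent{\it Statement $(b)$ implies $(c)$.} Fix $0<\delta<1$. Choose a finite set of unit vectors $\zeta$, depending only on $d$, such that the cones $\{x\cdot\zeta\ge0.95|x|\}$ cover $\R^d$. Apply Proposition \ref{pos} to each $\zeta$. Take $j_0\ge4d+2$ so large that $2^{2-j_0}\le\delta$, that $2^{j_0}$ exceeds all the resulting numbers $s$, and that Lemma \ref{sparse} holds with $A=2d+4$.

Fix one $\zeta$ and one of the sequences $(j_m)$. Let $E_m$ be the finite set of strong vectors in $R_{j_m}\cap\C$. Proposition \ref{pos}, with all $n_\mu=0$, gives
\begin{equation}\label{gb}
2^{j_m}\le b(\nu)\le g(\nu)\le\delta\,\nu\cdot\zeta\le\nu\cdot\zeta,\qquad\nu\in E_m .
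\end{equation}
Put $\eta_m=2^{-j_m}$ and $\rho_m=2\sum_{l<m}\eta_l\le\delta$. For $\mu\in E_l$ set $\hat g(\mu)=g(\mu)+\rho_l\,\mu\cdot\zeta$. On $\C$ define $G_0=0$ and
\[
G_m(x)=\max\Big\{\sum_{\mu\in E_1\cup\cdots\cup E_m}t_\mu\hat g(\mu);\ \ t_\mu\ge0,\ \ x-\sum t_\mu\mu\in\C\Big\}.
\]
These functions are positively homogeneous and superadditive, hence concave. Moreover
\begin{equation}\label{Gb}
0\le G_{m-1}(x)\le G_m(x)\le2\delta\,x\cdot\zeta .
\end{equation}

We claim that
\begin{equation}\label{Ginc}
G_m(\nu)\ge G_{m-1}(\nu)+b(\nu),\qquad\nu\in E_m .
\end{equation}
Since $G_m(\nu)\ge\hat g(\nu)$, it suffices to bound $\hat g(\nu)$ from below. For $m=1$ we use \eqref{gb}. For $m\ge2$ let $(t_\mu)$ realize $G_{m-1}(\nu)$, and put
\[
n_\mu=\lfloor(1-\eta_l)t_\mu\rfloor\quad(\mu\in E_l,\ l<m),\qquad\gamma=\nu-\sum n_\mu\mu .
\]
Then $\gamma\in\C\cap\Z^d$. By \eqref{gb},
\[
|\gamma|\ge\gamma\cdot\zeta\ge\eta_lt_\mu\,\mu\cdot\zeta\ge t_\mu\ge n_\mu,\qquad\mu\in E_l.
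\]
In particular $\gamma\ne0$, since $\gamma=\nu$ when all $t_\mu$ vanish. So Proposition \ref{pos}$(ii)$ applies.

To bound the rounding error, write $j=j_{m-1}$ and $Q=4^{j+1}$. All the vectors $\mu$ involved have length at most $Q$. As $j_m>(2d+4)j$ and $j\ge4d+2$,
\[
\sum_\mu g(\mu)\le(3Q)^dQ\le2^{j_m-j}\le\eta_{m-1}\,\nu\cdot\zeta .
\]
Also $\rho_l+\eta_l\le\rho_m-\eta_{m-1}$ for $l<m$, and $\sum t_\mu\,\mu\cdot\zeta\le\nu\cdot\zeta$. Using \eqref{gb} we get
\begin{align*}
g(\nu)&\ge b(\nu)+\sum_{l<m}\sum_{\mu\in E_l}t_\mu\big(\hat g(\mu)-(\rho_l+\eta_l)\,\mu\cdot\zeta\big)-\sum_\mu g(\mu)\\
&\ge b(\nu)+G_{m-1}(\nu)-\rho_m\,\nu\cdot\zeta .
\end{align*}
This proves \eqref{Ginc}.

Next we turn the functions $G_m$ into seminorms. Define
\[
\ell_m(x)=\begin{cases}\max\{36\delta|x|,\ 40\delta\,x\cdot\zeta-G_m(x)\},&x\in\C,\\ 36\delta|x|,&x\notin\C.\end{cases}
\]
This function is positively homogeneous, nonincreasing in $m$, and lies between $0$ and $40\delta|x|$. It is convex in the interior of $\C$, and it equals $36\delta|x|$ on the open set $\{x\cdot\zeta<0.9|x|\}$. These two sets cover $\R^d\setminus\{0\}$, because $\sqrt3/2<0.9$. Thus $\ell_m$ is continuous on $\R^d$ and convex on every line missing the origin. By continuity it is convex on $\R^d$.

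If $x\cdot\zeta\ge0.95|x|$, then \eqref{Gb} shows that the second entry realizes the maximum. So \eqref{Ginc} yields
\[
\ell_{m-1}(\nu)-\ell_m(\nu)\ge b(\nu)\qquad\mbox{for $\nu\in E_m$ with }\nu\cdot\zeta\ge0.95|\nu|.
\]
To each $j\ge j_0$ assign the seminorm $\ell_m(x)+\ell_m(-x)$, where $m=\#\{l;\ j_l<j\}$. Let $h_j(x)$ be the sum of these seminorms over all $\zeta$ and all the sequences, plus $2^{1-j}|x|$. The $h_j$ decrease, and they are bounded by $C\delta|\cdot|$ with $C$ depending only on $d$. The decrement in \eqref{S} holds for strong vectors by the last display, and for the others by \eqref{weak}. Since $\delta$ is arbitrary, $(c)$ follows.

\medskip
\noindent{\it Statement $(c)$ implies $(a)$.} Choose $\sigma>0$ so that $H$ is holomorphic and bounded for $|{\rm Im}\,q|,|p|,|\e|<4\sigma$, and take the norms of Lemma \ref{scale}.

Write $k=(u,v)$ and expand $\nabla H(\theta+u,v,\e)$ in powers of $k$. By Cauchy's estimates, the coefficients of order $n$ have norms $\|\cdot\|_{\sigma|\cdot|}$ at most $C^{n+1}$. Hence $(k,\e)\mapsto\nabla H(K)$ is holomorphic on a fixed ball for each norm $\|\cdot\|_t$. On a smaller ball its first two derivatives are bounded independently of $t$. Below, $\eta>0$ is a fixed small number, $|\e|\le\eta$, and $C$ denotes constants independent of $t$.

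For matrices with $2d$ rows write $[A,B]=A^TJB$. To an approximate solution $K$ we attach
\begin{gather*}
E=\p K-J\nabla H(K),\qquad \cL\xi=\p\xi-JH''(K)\xi,\\
L=DK,\qquad N=\binom{0}{(I+Du)^{-T}},\qquad\Omega=[L,L],\qquad T=[N,\cL N].
\end{gather*}
We have $\cL L=DE$, $[L,N]=-[N,L]=I$ and $[N,N]=0$. The symmetry of $H''$ gives $\p[A,B]=[\cL A,B]+[A,\cL B]$. Therefore
\begin{equation}\label{id}
\p\Omega=[DE,L]+[L,DE],\qquad[L,\cL N]=-[DE,N].
\end{equation}
With $q=\theta+u$, the entries of $\Omega$ are $\p_{\theta_l}(v\cdot\p_{\theta_j}q)-\p_{\theta_j}(v\cdot\p_{\theta_l}q)$. Also $[L,E]=\Omega\omega+\nabla_\theta(H\circ K)$. Hence
\begin{equation}\label{mean}
\langle\Omega\rangle=0,\qquad\langle[L,E]\rangle=0 .
\end{equation}

Let $t\in\frac12\Z$ be large, let $M=\exp(2^t)$, and assume that
\begin{equation}\label{ind}
\|k\|_t,\ \|Dk\|_t,\ \|D^2k\|_t\le\eta,\qquad\|E\|_t,\ \|\Omega\|_t\le M^{-12}.
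\end{equation}
Then $L$, $N$ and $T$ are within $C\eta$ of $\binom I0$, $\binom0I$ and $H_0''(0)$. For small $\eta$ it follows that $\langle T\rangle^{-1}$ is bounded, and that every vector function $Y$ satisfies
\begin{equation}\label{frame}
\|Y\|_s\le C\big(\|[L,Y]\|_s+\|[N,Y]\|_s\big),\qquad s\ge t .
\end{equation}
Define
\[
\psi=c-\G[L,E],\qquad\varphi=\G\big([N,E]+T\psi\big),\qquad\xi=L\varphi+N\psi,\qquad K_+=K+\xi,
\]
where the constant vector $c$ is determined by $\langle[N,E]+T\psi\rangle=0$. By \eqref{hom} and \eqref{loss},
\begin{equation}\label{corr}
\begin{gathered}
\|\psi\|_t,\ \|\p\varphi\|_t\le CM^{-11},\qquad\|\varphi\|_t,\ \|\xi\|_t\le CM^{-10},\\
\|D\xi\|_{t+1/4}\le CM^{-9},\qquad\|D^2\xi\|_{t+1/2}\le CM^{-8}.
\end{gathered}
\end{equation}

We have $E+\cL\xi=(DE)\varphi+Y$, where $Y=E+L\p\varphi+(\cL N)\psi+N\p\psi$. From \eqref{hom}, \eqref{id} and \eqref{mean},
\[
[L,Y]=\Pi[L,E]+\Omega\,\p\varphi-[DE,N]\psi,\qquad[N,Y]=\Pi\big([N,E]+T\psi\big).
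\]
So \eqref{loss} and \eqref{frame} give $\|Y\|_{t+1/4}\le CM^{-22}$. Moreover $\|(DE)\varphi\|_{t+1/4}\le CM^{-21}$. The new error $E_+$ differs from $E+\cL\xi$ by a term of norm at most $C\|\xi\|_t^2$. Hence
\[
\|E_+\|_{t+1/4}\le CM^{-20}.
\]
By \eqref{corr} we have $\|\Omega_+\|_{t+1/4}\le CM^{-9}$. Applying \eqref{hom}, \eqref{id} and \eqref{mean} to $K_+$ gives
\[
\Omega_+=\Pi\Omega_++\G\big([DE_+,L_+]+[L_+,DE_+]\big),
\]
and so $\|\Omega_+\|_{t+1/2}\le CM^{-18}$.

The next value of $M$ is $M^{\sqrt2}$, and $12\sqrt2<17$. Thus the last two inequalities of \eqref{ind} hold for $K_+$ at time $t+\frac12$, provided that $t$ is large.

Start from $k=0$, where $\Omega=0$ and $E=O(\e)$. Choose the initial $t$ so large that the sum of $CM^{-8}$ over all steps is less than $\eta$. Then restrict $\e$ to a complex disc on which \eqref{ind} holds initially. By induction \eqref{ind} holds at every step. The iterates are holomorphic in $(\theta,\e)$ and real for real arguments. Since $w_t\ge\frac\sigma2|\cdot|$, they converge uniformly for $|{\rm Im}\,\theta|<\sigma/2$ and $\e$ in this disc. The limit solves \eqref{inv}, and $k=0$ at $\e=0$. This proves $(a)$, and the theorem.\qed

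\section{Proof of Theorem \ref{t2}}\label{s3}

\subsection{Two arithmetic lemmas}

Put $a_j=\max_{\nu\in R_j}b(\nu)/|\nu|$, with $a_j=0$ if $R_j$ is empty. The maximum exists because $b$ is bounded on $R_j$.

\begin{lemma}\label{ab}
For $\tau\ge1$, the series $\sum a_j^\tau$ converges if and only if $\sum\beta_k^\tau$ does.
\end{lemma}

\begin{proof}
The terms with $\beta_k<2^{-k}$ may be ignored. Assign every other $k$ to an index $j$ such that the maximum defining $\beta_k$ is attained in $R_j$. Then $\beta_k\le2\cdot2^{j-k}$ and $2^{j-k}\le a_j$. Summing a geometric series, the indices $k$ assigned to $j$ contribute at most $2(2a_j)^\tau$ to $\sum\beta_k^\tau$.

Conversely, if $a_j$ is attained at $\nu$, assign $j$ to $k=\lceil\log_2|\nu|\rceil$. Then $a_j\le4\cdot2^{j-k}$ and $2^{j-k}\le\beta_k$. The indices $j$ assigned to $k$ contribute at most $2(4\beta_k)^\tau$ to $\sum a_j^\tau$.
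\end{proof}

The next lemma allows us to prescribe the directions and the depths of all strong vectors. Let $\pi:\R^d\to\R^{d-1}$ delete the last coordinate.

\begin{lemma}\label{real}
Let $y_m\in\R^{d-1}$ be unit vectors, and let $0<\alpha_m\le1$ and $\eta_m>0$, for $m\ge1$. Every nonempty open set $U\subset\R^d$ contains a nonresonant $\omega$ with $\omega_d\ne0$ for which there are vectors $\nu_m\in R_{j_m}$, with $j_{m+1}\ge j_m+2$ and $|\nu_{m+1}|\ge2|\nu_m|$, such that:
\begin{itemize}
\item[$(i)$] $\big|\pi\nu_m/|\pi\nu_m|-y_m\big|\le\eta_m$ and $\frac12\alpha_m|\pi\nu_m|\le b(\nu_m)\le\alpha_m|\pi\nu_m|$.
\item[$(ii)$] With finitely many exceptions, every strong vector is an integer multiple of some $\nu_m$ and lies in $R_{j_m-1}\cup R_{j_m}$.
\item[$(iii)$] For $\tau\ge1$, the series $\sum\beta_k^\tau$ converges if and only if $\sum\alpha_m^\tau$ does.
\end{itemize}
\end{lemma}

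\begin{proof}
Call $\omega$ Diophantine if $\inf_{\mu\ne0}|\mu|^d|\omega\cdot\mu|>0$. Almost every vector is Diophantine. Fix a closed ball in $U\cap\{\omega_d\ne0\}$ and a Diophantine $\omega^0$ in its interior. Choose $c>0$ with $|\omega^0\cdot\mu|\ge2c\exp(-|\mu|^{1/3})$ for all $\mu\ne0$. We construct Diophantine vectors $\omega^m$ in the interior of the ball and primitive vectors $\nu_m$ such that
\begin{align}
&e^{-\alpha_l|\pi\nu_l|}<\omega^m\cdot\nu_l<e^{1-\alpha_l|\pi\nu_l|},&&1\le l\le m,\label{c1}\\
&|\omega^m\cdot\mu|\ge c(1+2^{-m})\exp(-|\mu|^{1/3}),&&\mu\notin\{0\}\cup\Z\nu_1\cup\cdots\cup\Z\nu_m.\label{c2}
\end{align}

Given $\omega^{m-1}$, take $x$ orthogonal to it with $\pi x=y_m$. Let $\nu_m$ be a lattice point nearest to a large positive multiple of $x$, divided by the greatest common divisor of its entries. As the multiple grows, $\omega^{m-1}\cdot\nu_m$ stays bounded and the direction of $\nu_m$ tends to that of $x$. This direction is irrational, so $n=|\nu_m|\to\infty$.

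Let $Z$ be the cylinder of those $\omega$ which satisfy \eqref{c1} for $l=m$ and whose projection to $\nu_m^\perp$ is within $1/n$ of that of $\omega^{m-1}$. All points of $Z$ are within $O(1/n)$ of $\omega^{m-1}$. For large $n$ they lie in the interior of the ball and satisfy \eqref{c1} for $l<m$. Since $\omega^{m-1}$ is Diophantine, $(\omega\cdot\mu)/(\omega^{m-1}\cdot\mu)\to1$ uniformly for $\omega\in Z$ and $0<|\mu|\le n^{1/(d+2)}$. So \eqref{c2} holds on $Z$ for these $\mu$.

If $\mu\notin\Z\nu_m$, the Gram determinant of $\mu,\nu_m$ is a positive integer. Thus the projection of $\mu$ to $\nu_m^\perp$ has length at least $1/n$, and \eqref{c2} fails for this $\mu$ on a fraction at most $Cn^2\exp(-|\mu|^{1/3})$ of $Z$. The sum of these fractions over $|\mu|>n^{1/(d+2)}$ tends to zero. Hence a suitable $\omega^m\in Z$ exists.

Let the lengths $|\nu_m|$ grow fast enough. Then $\omega^m$ converges to a nonresonant $\omega$ in the ball, and $(i)$ and the growth conditions hold. Outside the sets $\Z\nu_m$ we have $b(\mu)\le|\mu|^{1/3}-\log c$, so only finitely many such $\mu$ are strong.

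If $k\nu_m$ is strong, then $|k|\le b(\nu_m)^2/|\nu_m|\le b(\nu_m)$. Therefore $b(k\nu_m)=b(\nu_m)-\log|k|$ lies between $b(\nu_m)/2$ and $b(\nu_m)$. This proves $(ii)$.

Since $\omega_d\ne0$, we have $|\nu_m|\le C|\pi\nu_m|$, and so $a_{j_m}\ge\alpha_m/(2C)$. For large $j$, statements $(i)$, $(ii)$ and \eqref{weak} give $a_j\le\max\{\alpha_m,2^{-j}\}$ if $j\in\{j_m-1,j_m\}$, and $a_j\le2^{-j}$ otherwise. Now $(iii)$ follows from Lemma \ref{ab}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

\noindent$(a)$ If $\sum\beta_k<\infty$, then $\sum a_j<\infty$. The seminorms $h_j=(\sum_{l\ge j}a_l)|\cdot|$ satisfy \eqref{S} when $j_0$ is large.

Now assume \eqref{S} with $\delta=1$. Each $h_j$ is $1$-Lipschitz. If $a_j$ is attained at $\nu$, then $\nu/|\nu|$ is within $Ce^{-2^j}$ of a unit vector $x_j\in\omega^\perp$. Hence
\[
1\ge h_j(x_j)-h_{j+1}(x_j)\ge a_j':=\max\{a_j-2Ce^{-2^j},0\}.
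\]
Let $B_j\subset\omega^\perp$ be the convex body whose support function is the restriction of $h_j+|\cdot|$ to $\omega^\perp$. These bodies are nested, and each is a union of unit balls of dimension $d-1$. One such ball touches the supporting hyperplane of $B_j$ with outer normal $x_j$. So $B_j\setminus B_{j+1}$ contains the interior of a cap of height $a_j'$ of a unit ball. The volume of this cap is at least $c\,(a_j')^{d/2}$, where $c>0$ depends only on $d$.

The caps are disjoint and lie in a bounded set. Therefore $\sum a_j^{d/2}<\infty$, and Lemma \ref{ab} gives $\sum\beta_k^{d/2}<\infty$.

\medskip
\noindent$(b)$ Fix a closed spherical cap of positive radius, consisting of unit vectors of $\R^{d-1}$ with positive entries. For each integer $r\ge3$ choose a maximal subset $\mathcal Y_r$ of this cap such that $y\cdot y'\le1-1/r$ for distinct $y,y'\in\mathcal Y_r$. By maximality, $\#\mathcal Y_r\ge c\,r^{(d-2)/2}$.

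List $\mathcal Y_3,\mathcal Y_4,\ldots$ one after another as a sequence $(y_m)$. We say that $m$ belongs to round $r$ if $y_m$ is listed as an element of $\mathcal Y_r$. In that case put
\[
\alpha_m=\eta_m=A_r:=\frac1{r\log^2r}.
\]
For $\tau<d/2$ we have $\sum\alpha_m^\tau\ge c\sum r^{(d-2)/2}A_r^\tau=\infty$. So it remains to show that the vector $\omega$ given by Lemma \ref{real} belongs to $\mathcal S$.

Let $0<\delta\le1$ and $\rho_r=\frac\delta2+4\sum_{l\ge r}A_l$. For large $r$ we have $\rho_r\le\delta$ and $(1-1/r)\rho_r\le\rho_{r+1}$. For $m$ in such a round, let $f_m$ be the support function of
\[
B_m=\{y\in\R^{d-1};\ |y|\le\rho_r,\ \ |y\cdot y_l|\le\rho_{r+1}\mbox{ for all $l<m$ in round }r\}.
\]
These symmetric convex sets decrease with $m$, also between consecutive rounds. We have $\rho_ry_m\in B_m$ and $f_{m+1}(y_m)\le\rho_{r+1}$. Thus $f_m(y_m)-f_{m+1}(y_m)\ge4\alpha_m$. Since the $f_m$ are $1$-Lipschitz, Lemma \ref{real}$(i)$ gives
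\[
f_m(\pi\nu)-f_{m+1}(\pi\nu)\ge2\alpha_m|\pi\nu|\ge2b(\nu),\qquad\nu\in\Z\nu_m\setminus\{0\}.
\]
Define
\[
h_j(x)=2^{1-j}|x|+\begin{cases}f_m(\pi x),&j_{m-1}<j<j_m,\\ \frac12\big(f_m(\pi x)+f_{m+1}(\pi x)\big),&j=j_m.\end{cases}
\]
By Lemma \ref{real}$(ii)$ and \eqref{weak}, these seminorms satisfy \eqref{S} for large $j_0$, with $2\delta$ in place of $\delta$. Hence $\omega\in\mathcal S$.

\medskip
\noindent$(c)$ Apply Lemma \ref{real} with $y_m=y$ fixed, $\alpha_m=1/m$ and $\eta_m=2^{-m}$. Then $\sum\beta_k^\tau<\infty$ for $\tau>1$. Let $x\in\omega^\perp$ satisfy $\pi x=y$, and put $x_m=\nu_m/|\pi\nu_m|$. We have $|x_m-x|\le C(2^{-m}+e^{-b(\nu_m)})$, which is summable. If \eqref{S} held with $\delta=1$, then for large $m$
\[
h_{j_m}(x)-h_{j_m+1}(x)\ge\frac1{2m}-2|x_m-x|.
\]
The left sides have a finite sum and the right sides do not. So $\omega\notin\mathcal S$.\qed

\section{Proof of Theorem \ref{t3}}\label{s4}

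Take the weights $w_t$ of Lemma \ref{scale} with $\sigma=1$. For a power series $F=\sum F_kz^k$ put $\|F\|_t=\sum|F_k|e^{w_t(k)}$. This is again a Banach algebra norm.

In this section $\p=\sum\omega_lz_l\,\p/\p z_l$, and ${\bf e}_1,\ldots,{\bf e}_d$ is the standard basis. The homological operator $\p-\Lambda$ multiplies the monomial $z^k{\bf e}_l$ by $\omega\cdot\nu$, where $\nu=k-{\bf e}_l$. For monomials of degree at least two, $\nu\ne0$. On vector series of order at least two, let $\Pi$ keep the monomials with $|\omega\cdot\nu|\le1/M$. Let $\G$ annihilate these monomials and divide the others by $\omega\cdot\nu$. Then
\[
(\p-\Lambda)\G=I-\Pi,\qquad\|\G F\|_t\le M\|F\|_t.
\]
Since $|w_t(k)-w_t(k-{\bf e}_l)|\le1$, the estimates \eqref{loss} hold up to a constant factor.

Write $X(z)=\Lambda z+f(z)$. We look for $\Phi(z)=z+O(|z|^2)$ such that $E=\p\Phi-X(\Phi)$ vanishes. Replace $f(z)$ by $r^{-1}f(rz)$ with $r$ small. Then $\Phi\mapsto f(\Phi)$ and its first two derivatives are as small as we wish on the ball $\|\Phi-{\rm id}\|_t\le1$, uniformly in $t$.

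Let $t\in\frac12\Z$ be large and $M=\exp(2^t)$. Assume that
\[
\|\Phi-{\rm id}\|_t,\ \|D\Phi-I\|_t\le\tfrac12,\qquad\|E\|_t\le M^{-12}.
\]
Put $F=(D\Phi)^{-1}E$, $\varphi=-\G F$ and $\xi=(D\Phi)\varphi$. These series have order at least two, and
\[
\|\varphi\|_t,\ \|\xi\|_t\le CM^{-11},\qquad\|D\xi\|_{t+1/4}\le CM^{-10}.
\]
Differentiating the definition of $E$ gives $DE=\p D\Phi+(D\Phi)\Lambda-DX(\Phi)D\Phi$. Consequently
\[
E+\p\xi-DX(\Phi)\xi=D\Phi\,\big(F+(\p-\Lambda)\varphi\big)+(DE)\varphi=D\Phi\,\Pi F+(DE)\varphi .
\]
The error $E_+$ of $\Phi+\xi$ differs from this by a term of norm at most $C\|\xi\|_t^2$. Hence
\[
\|E_+\|_{t+1/2}\le CM^{-22}\le(M^{\sqrt2})^{-12}.
\]

Start from $\Phi={\rm id}$, choosing first $t$ large and then $r$ small. The assumptions persist at every step, and the iterates converge uniformly on the unit polydisc. The limit is tangent to the identity and satisfies $D\Phi(z)\Lambda z=X(\Phi(z))$. So it linearizes \eqref{vf}.

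For the second assertion, use the construction in the proof of Theorem \ref{t2}$(b)$ with
\[
U=\{\omega;\ \omega_1,\ldots,\omega_{d-1}>0>\omega_d\}.
\]
For large $m$ the entries of $\pi\nu_m$ are positive. Since $\omega\cdot\nu_m\to0$, so is the last entry of $\nu_m$. The lengths $|\nu_m|$ lie in distinct dyadic intervals, and $b(\nu_m)/|\nu_m|\ge c\,\alpha_m$. As $\sum\alpha_m=\infty$, these vectors alone make Brjuno's series diverge.\qed

\end{document}
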